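\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{question}[subsection]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\pdt}{pdt}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\TV}{TV}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{A quadratic lifting theorem for XOR functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\mathbb{F}_2^n \rightarrow \{0,1\}$, and suppose that two
players holding $x$ and $y$ can compute $f(x+y)$ by exchanging $D$
bits. How many parity queries are needed to compute $f$?

Hatami, Hosseini and Lovett showed that $O(D^6)$ queries suffice. We
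reduce this to $O(D^2)$. In fact $O(N^0N^1)$ queries suffice, where
$N^0$ and $N^1$ are the two nondeterministic communication
complexities of $f(x+y)$, and this bound is optimal up to the
constant.

The proof has an analytic part and a combinatorial part. The first is
an entropic relative of Chang's theorem, which we derive from the
polynomial Freiman--Ruzsa theorem. The second is a potential argument
which builds the tree without searching for a monochromatic subspace.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{XOR function} attached to $f:\F_2^n \rightarrow \{0,1\}$ is
$f^\oplus(x,y):=f(x+y)$. Let $D(f^\oplus)$ be its deterministic
two-party communication complexity. A \emph{parity decision tree} for
$f$ computes $f(x)$ by adaptively querying linear forms in $x$, and
$\pdt(f)$ is the least depth of such a tree. The players can evaluate a
linear form at $x+y$ with two bits, so $D(f^\oplus) \leq 2\pdt(f)$. Our
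subject is the converse.
\begin{question}
How large can $\pdt(f)$ be in terms of the communication complexity of
$f^\oplus$?
\end{question}
The two models were compared, largely with the log-rank conjecture in
mind, in \cite{MO,ZS,TWXZ}. Yao \cite{Y} found a polynomial relation
when there are four players, and Hatami, Hosseini and Lovett
\cite{HHL} found one for two.
\begin{theorem}[Hatami, Hosseini and Lovett]\label{hhl}
Every $f:\F_2^n \rightarrow \{0,1\}$ has $\pdt(f) \ll D(f^\oplus)^6$.
\end{theorem}
This is the best bound that we know of in the literature. Four of the
six powers come from Sanders's work \cite{S} on the Bogolyubov--Ruzsa
lemma, where the exponent $4$ has recently been lowered to $3$ by Fei
\cite{F} and by Hosseini, Kelley and Lovett \cite{HKL}. Such progress
does not affect the other two powers, so that even a linear
Bogolyubov--Ruzsa bound, inserted in the same place, would leave a
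cube. We prove the following.
\begin{theorem}\label{det}
Every $f:\F_2^n \rightarrow \{0,1\}$ has $\pdt(f) \ll D(f^\oplus)^2$.
\end{theorem}
Much less than a protocol is needed. For $i \in \{0,1\}$ let
$N^i(f^\oplus)$ be the base $2$ logarithm of the least number of
rectangles whose union is $\{(x,y):f(x+y)=i\}$, so that $N^i(f^\oplus)
\leq D(f^\oplus)$. A classical theorem of Aho, Ullman and Yannakakis
\cite{AUY} turns the two covers into a protocol of cost $O(N^0N^1)$. We
show that for XOR functions this protocol may be taken to be a parity
decision tree.
\begin{theorem}\label{nondet}
Every non-constant $f:\F_2^n \rightarrow \{0,1\}$ has
\begin{equation*}
\pdt(f) \ll N^0(f^\oplus)N^1(f^\oplus).
\end{equation*}
For every $k \geq 1$ there is an $f$ with $N^0(f^\oplus),N^1(f^\oplus)
\ll k$ and $\pdt(f)=k^2$.
\end{theorem}
For comparison, Theorem \ref{hhl} and \cite{AUY} together give
$(N^0N^1)^6$. Theorem \ref{nondet} contains Theorem \ref{det} and
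settles the nondeterministic form of the question. We do not determine
whether the exponent in Theorem \ref{det} itself is optimal.

The same proof handles zero-error randomized protocols. Let
$R_0(f^\oplus)$ be the least worst-case cost of a public-coin protocol
which is never wrong but may, on each input, decline to answer with
probability at most $1/2$.
\begin{corollary}\label{lasvegas}
Every $f:\F_2^n \rightarrow \{0,1\}$ has $\pdt(f) \ll R_0(f^\oplus)^2$.
\end{corollary}
All implied constants in the paper are absolute. In particular there is
no dependence on $n$.

\section{Sumset certificates, entropy and spread sources}

The results above are consequences of a statement about sumsets. Given
a non-constant $f$ and $i \in \{0,1\}$, let $s^i(f)$ be the least real
$s$ with the following property: for every $x \in f^{-1}(i)$ there is a
set $A_x \subset \F_2^n$ of density at least $2^{-s}$ such that
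\begin{equation*}
x+A_x+A_x \subset f^{-1}(i).
\end{equation*}
We think of $A_x$ as a \emph{sumset certificate} for $x$. Since
$A_x+A_x$ is not the whole space, $A_x$ has density at most $1/2$, and
so $s^i(f) \geq 1$.
\begin{theorem}\label{main}
Every non-constant $f:\F_2^n \rightarrow \{0,1\}$ has $\pdt(f) \ll
s^0(f)s^1(f)$.
\end{theorem}
If the sets $A_x$ are required to be subspaces then this is a theorem
of Zhang and Shi \cite{ZS}. One cannot pass to that case one
certificate at a time. The familiar example of a Hamming ball shows
that $A$ may have density about $1/4$ while $A+A$ contains no subspace
of bounded codimension.

\begin{proof}[Proof of Theorem \ref{nondet} and Corollary \ref{lasvegas}]
Let $f(x)=i$. In an optimal cover some rectangle contains a proportion
at least $2^{-N^i(f^\oplus)}$ of the pairs $(u,u+x)$. Let $A_x$ be the
set of the corresponding $u$. The rectangle contains $(u,u'+x)$ for all
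$u,u' \in A_x$, so $s^i(f) \leq N^i(f^\oplus)$. Similarly, the coins of
a zero-error protocol can be fixed so that it answers on at least half
of the pairs $(u,u+x)$, and hence $s^i(f) \leq R_0(f^\oplus)+1$. Both
upper bounds now follow from Theorem \ref{main}.

For the example let $n=k^2$, split $x$ into blocks $x_1,\dots,x_k \in
\F_2^k$, and put $f(x)=1$ if some block is zero. Then $f$ has an odd
number, $(2^k-1)^k$, of zeros, so its degree over $\F_2$ is $n$ and
$\pdt(f)=n$. Clearly $N^1(f^\oplus) \leq k+\log_2k$. If
$\ell_1,\dots,\ell_k$ are independent uniformly random linear forms then
$\{x:\ell_j(x_j)=1 \text{ for all } j\}$ lies in $f^{-1}(0)$, and
contains any given zero of $f$ with probability $2^{-k}$. So some
$n2^k$ sets of this form cover $f^{-1}(0)$. Each gives rise to at most
$2^k$ rectangles, whence $N^0(f^\oplus) \leq 2k+\log_2 n$.
\end{proof}

We shall measure certificates by entropy. From now on $G$ is a finite
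dimensional vector space over $\F_2$, and $\pi_V:G \rightarrow G/V$ is
the quotient map of a subspace $V$. Random variables take finitely many
values. Entropy $H$ and mutual information $I$ are in bits, while the
Kullback--Leibler divergence $\KL$ uses natural logarithms. We write
$\TV$ for total variation distance and $\mu_G$ for the uniform
distribution on $G$.

A \emph{source} on $G$ is a pair $(X;\sigma)$ of jointly distributed
random variables, with $X$ taking values in $G$. We call $\sigma$ the
\emph{label} and often suppress it. An ordinary random variable is a
source with constant label. The \emph{deficiency} of the source is
\begin{equation*}
\df X:=\dim G-H(X|\sigma).
\end{equation*}
We write $X/V$ for the source $(\pi_VX;\sigma)$ on $G/V$, and say that
$X$ is \emph{$\kappa$-spread} if
\begin{equation*}
\df(X/V) \leq \kappa \cod V \text{ for every subspace } V \leq G.
\end{equation*}
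This is a condition on average over the label; the individual
conditional laws of a spread source may be very structured. The
analytic input to Theorem \ref{main} is the next result.
\begin{theorem}\label{mixing}
Let $\kappa>0$, let $(Z;\sigma)$ be a $\kappa$-spread source on $G$, and
let $B$ be an independent $G$-valued random variable. If $\nu_\sigma$ is
the law of $Z+B$ given $\sigma$, then
\begin{equation*}
\E \TV(\nu_\sigma,\mu_G) \ll \sqrt{\kappa \df B}.
\end{equation*}
\end{theorem}

Four sections remain. In \S\ref{basics} we collect the elementary
properties of sources, and in \S\ref{contraction} we show that adding a
spread source removes a fixed proportion of any deficiency. Theorem
\ref{mixing} is deduced from this in \S\ref{sampling}, and Theorem
\ref{main} is proved in \S\ref{tree}.

\section{Entropy relative to subspaces}\label{basics}

The \emph{sum} of sources $(X;\sigma)$ and $(T;\tau)$ is
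$(X+T;\sigma,\tau)$, where the two are taken to be independent. Its
deficiency is at most $\min\{\df X,\df T\}$. Passing to a quotient cannot
increase deficiency either. We do not distinguish between sources which
differ by a bijective recoding of the label, or by the addition to $X$
of a function of the label.

Suppose that $G=V_0 \geq V_1 \geq \dots \geq V_r=\{0\}$. Choose
complements $V_{i-1}=G_i \oplus V_i$, and write $X=X[1]+\dots+X[r]$ with
$X[i] \in G_i$. The $i$th \emph{layer} of $X$ is the source
\begin{equation*}
L_iX:=(X[i];\sigma,X[1],\dots,X[i-1])
\end{equation*}
on $G_i \cong V_{i-1}/V_i$. By our convention it does not depend on the
complements. The chain rule gives
\begin{equation}\label{layer}
\df\big((L_iX)/(W/V_i)\big)=\df(X/W)-\df(X/V_{i-1})
\text{ for } V_i \leq W \leq V_{i-1}.
\end{equation}
In particular $\df L_1X+\dots+\df L_iX=\df(X/V_i)$. Since conditioning
does not increase entropy, we also have
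\begin{equation}\label{layersum}
\df(X+T) \leq \sum_{i=1}^r{\df(L_iX+L_iT)}.
\end{equation}
We write $X_V$ for the second layer of the chain $G \geq V \geq \{0\}$.
Thus $X_V$ is obtained by adding $\pi_VX$ to the label and translating
$X$ into $V$, and
\begin{equation}\label{split}
\df X_V=\dim V-H(X|\pi_VX,\sigma)=\df X-\df(X/V).
\end{equation}

It is useful to regard a source as noise. Let $u$ be uniform on $G$ and
independent of everything else. An \emph{observation through $X$} is
the pair $Y=(u+X,\sigma)$. Let $Y'$ be an observation of the same $u$
through an independent source $(T;\tau)$. As $u+X$ is independent of
$(X,\sigma,T,\tau)$, we have
\begin{equation}\label{obs}
\df(X/V)=I(\pi_Vu:Y) \text{ and } \df(X+T)=I(Y:Y').
\end{equation}
Moreover $Y$ and $Y'$ are independent given $u$, so
\begin{equation}\label{loss}
\df X-\df(X+T)=I(u:Y|Y').
\end{equation}

Let $(X_j;\sigma_j)$ be independent copies of $(X;\sigma)$ and put
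\begin{equation*}
X^{(m)}:=(X_1;X_1+X_2,\dots,X_1+X_m,\sigma_1,\dots,\sigma_m).
\end{equation*}
An observation through $X^{(m)}$ carries the same information as $m$
observations through $X$ which are independent given $u$. Hence
$\df X^{(m)} \leq m\df X$. Comparing labels shows that
$(X^{(m)})_V=(X_V)^{(m)}$.
\begin{lemma}\label{localize}
Let $X$ be a source on $G$, $m \in \mathbb{N}$ and $\kappa>0$. There is a
subspace $V$ with $\cod V \leq \kappa^{-1}m\df X$ such that
$(X_V)^{(m)}$ is $\kappa$-spread on $V$.
\end{lemma}
\begin{proof}
Choose $V$ to maximize $\df(X^{(m)}/V)-\kappa\cod V$. Comparison with
$G$ bounds the codimension. Comparison with the subspaces of $V$,
together with \eqref{layer}, shows that $(X^{(m)})_V$ is
$\kappa$-spread.
\end{proof}

\section{Entropy contraction by spread sources}\label{contraction}

Chang's theorem \cite{C} says that, once a few characters have been set
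aside, convolution with a dense set contracts $L^2$ by a constant
factor. By Lemma \ref{localize} the following is a statement of the same
kind for entropy.
\begin{proposition}\label{contract}
There are absolute constants $\kappa_0,c_0 \in (0,1/2)$ such that if $T$
is a $\kappa_0$-spread source on $G$ then
\begin{equation*}
\df(X+T) \leq (1-c_0)\df X \text{ for every source $X$ on $G$}.
\end{equation*}
\end{proposition}
It is essential here that $\df X$ may be far smaller than $\df T$. We
close the gap by repeating observations, and the next lemma guarantees
that the repetitions bring new information.
\begin{lemma}\label{growth}
There is an absolute constant $c_1 \in (0,1)$ such that if $M$ is a power
of $2$ and $X^{(M)}$ is $\frac{1}{10}$-spread, then $\df X^{(M)} \geq
c_1M\df X$.
\end{lemma}

\subsection{Proof of Proposition \ref{contract}}

Suppose first that $\df X=s\dim G$ and that $X$ is $s$-spread. We claim
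that every source $T$, spread or not, has
\begin{equation}\label{balanced}
\df(X+T) \leq (1-c_1/2)\df X+40s\df T.
\end{equation}
This is trivial if $s=0$ or $s>1/20$. Otherwise let $M$ be a power of
$2$ with $1/(40s)<M \leq 1/(20s)$. Lemma \ref{localize} provides $V$ with
$\cod V \leq \frac12\dim G$ such that $(X_V)^{(M)}$ is
$\frac{1}{10}$-spread. Since $X$ is $s$-spread, \eqref{split} gives
$\df X_V \geq \frac12\df X$. So by Lemma \ref{growth},
\begin{equation*}
\df X^{(M)} \geq \df (X_V)^{(M)} \geq \tfrac12c_1M\df X.
\end{equation*}
Let $Y_1,\dots,Y_M$ be observations through $X$ and $Y'$ one through $T$,
all independent given $u$. Then
\begin{equation*}
M\,I(u:Y_1|Y') \geq I(u:Y_1,\dots,Y_M|Y') \geq \df X^{(M)}-\df T,
\end{equation*}
and \eqref{balanced} follows from \eqref{loss}.

For general $X$ we cut $G$ along critical subspaces, as is done for
Brascamp--Lieb inequalities \cite{BCCT}. Put $V_0=G$. While $V_{i-1} \neq
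\{0\}$, let $V_i$ be a proper subspace of $V_{i-1}$ maximizing
\begin{equation*}
s_i:=\frac{\df(X/V_i)-\df(X/V_{i-1})}{n_i}, \text{ where }
n_i:=\dim V_{i-1}-\dim V_i.
\end{equation*}
By \eqref{layer} the layer $L_iX$ is $s_i$-spread and has deficiency
$s_in_i$. Also $s_{i+1} \leq s_i$, since otherwise $V_{i+1}$ would have
been a better choice than $V_i$. Now \eqref{layersum} and
\eqref{balanced} give
\begin{equation*}
\df(X+T) \leq (1-c_1/2)\df X+40\sum_i{s_i\df L_iT}.
\end{equation*}
If $T$ is $\kappa_0$-spread then $\sum_{j \leq i}\df L_jT \leq
\kappa_0\sum_{j \leq i}n_j$ for every $i$. The $s_i$ are non-negative and
non-increasing, so summation by parts gives
\begin{equation*}
\sum_i{s_i\df L_iT} \leq \kappa_0\sum_i{s_in_i}=\kappa_0\df X.
\end{equation*}
Take $\kappa_0=c_1/160$ and $c_0=c_1/4$. \qed

\subsection{Proof of Lemma \ref{growth}}

We quote two results from the paper of Gowers, Green, Manners and Tao
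\cite{GGMT}. For $G$-valued random variables write
\begin{equation*}
d[A;B]:=H(A'+B')-\tfrac12H(A)-\tfrac12H(B),
\end{equation*}
where $A'$ and $B'$ are independent copies of $A$ and $B$. Let $U_V$ be
uniform on $V$.
\begin{itemize}
\item \emph{(Polynomial Freiman--Ruzsa, \cite[Theorem 1.8]{GGMT})} For
any $A$ and $B$ there is a subspace $V$ with $d[A;U_V]+d[B;U_V] \leq
11d[A;B]$. Directly from the definition,
$2d[A;U_V]=H(\pi_VA)+\df A_V$. So for every $A$ there is a subspace $V$
with
\begin{equation}\label{pfr}
H(\pi_VA)+\df A_V \leq 11d[A;A].
\end{equation}
\item \emph{(Entropic Balog--Szemer\'edi--Gowers,
\cite[Appendix A]{GGMT})} If $A$ and $B$ are jointly distributed and
$Z=A+B$, then
\begin{equation}\label{bsg}
\E_{z \sim Z}\,d[(A|Z=z);(B|Z=z)] \leq 3I(A:B)+2H(Z)-H(A)-H(B).
\end{equation}
\end{itemize}

As in Ar{\i}kan's polarization \cite{A}, a source has two
\emph{children},
\begin{equation*}
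X^-:=(X_1+X_2;\sigma_1,\sigma_2) \text{ and } X^+:=X^{(2)},
\end{equation*}
and the chain rule gives
\begin{equation}\label{conserve}
\df X^-+\df X^+=2\df X.
\end{equation}
We write $X^{+-}$ for $(X^+)^-$, and so on. Put $F(X):=\df X^-$, so that
$0 \leq F(X) \leq \df X$. By \eqref{obs} this is the information common to
two observations through $X$. While the average deficiency is the same
in every generation, the average of $F$ grows.
\begin{lemma}\label{twogen}
If $X^+$ is $\frac{1}{10}$-spread then, with $\eta:=10^{-3}$,
\begin{equation*}
F(X^{++})+F(X^{+-})+F(X^{-+})+F(X^{--}) \geq 4(1+\eta)F(X).
\end{equation*}
\end{lemma}
The first two steps of the proof are the fibring identity and the
endgame of \cite{GGMT}. Cohen and Zakharov \cite{CZ} have previously
bootstrapped \cite{GGMT} to obtain structure from a weak additive
hypothesis, with entropy in place of deficiency.
\begin{proof}
\emph{Step 1: an identity.} Take four independent copies of $X$, and put
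$S:=X_1+X_2+X_3+X_4$ and $\sigma:=(\sigma_1,\dots,\sigma_4)$. Then
\begin{equation*}
X^{+-}=(X_1+X_3;X_1+X_2,S,\sigma) \text{ and } X^{-+}=(X_1+X_3;S,\sigma).
\end{equation*}
Hence
\begin{equation*}
\df X^{+-}-\df X^{-+}=\Delta:=I(X_1+X_2:X_1+X_3|S,\sigma) \geq 0.
\end{equation*}
Combining this with \eqref{conserve} for $X^-$, we find that every source
satisfies
\begin{equation}\label{fibring}
F(X^+)+F(X^-)=2F(X)+\Delta \geq 2F(X).
\end{equation}
As $F(X^-) \leq \df X^-=F(X)$, it follows that $F(X^+) \geq F(X)$.

\emph{Step 2: subspaces depending on the label.} Condition on
$(S,\sigma)$, apply \eqref{bsg} with $A=X_1+X_3$ and $B=X_2+X_3$, and
average. By the symmetry of the four copies, the three entropy terms
cancel and the mutual information is $\Delta$. Given $A+B$, the
variables $A$ and $B$ are translates of each other. So the conditional
laws $R$ of $X^{+-}$ given its label satisfy $\E\,d[R;R] \leq 3\Delta$.

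Let $Q:=X^+$, let $(Q_i;\tau_i)$ for $1 \leq i \leq 4$ be independent
copies of $Q$, and put $\tau:=(\tau_1,\dots,\tau_4)$. We have
$X^{+-}=(Q_1+Q_2;\tau_1,\tau_2)$. Apply \eqref{pfr} to each of its
conditional laws to get a subspace $V(\tau_1,\tau_2)$. For $i<j$ put
$V_{ij}:=V(\tau_i,\tau_j)$, and let $\pi_{ij}$ be the quotient map. The
numbers
\begin{equation*}
e:=H(\pi_{ij}(Q_i+Q_j)|\tau) \text{ and } \rho:=\E\cod V_{ij}
\end{equation*}
do not depend on $i$ and $j$. By \eqref{split} we have $\df R \leq \cod
V+\df R_V$. Writing $\gamma \geq 0$ for the average of the last term, we
obtain
\begin{equation}\label{errors}
\rho \geq F(Q)-\gamma \text{ and } e+\gamma \leq 33\Delta.
\end{equation}
The $Q_i$ are independent given $\tau$, so $H(\pi_{ij}Q_i|\tau)$ and
$H(\pi_{ij}Q_j|\tau)$ are both at most $e$.

\emph{Step 3: the subspaces are nearly transverse.} Let $l \in \{i,j\}$,
and let $K$ be a subspace determined by the labels other than $\tau_l$.
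For each value $t$ of $\tau$,
\begin{equation*}
\cod(K+V_{ij})-H(\pi_{K+V_{ij}}Q_l|\tau=t) \leq
\cod K-H(\pi_KQ_l|\tau=t),
\end{equation*}
because deficiency does not increase under quotients. The entropy on
the left has average at most $e$. The right hand side has average at
most $\frac{1}{10}\E\cod K$, since $K$ is independent of $(Q_l,\tau_l)$
and $Q$ is $\frac{1}{10}$-spread. Therefore
\begin{align*}
\E\cod(K \cap V_{ij})&=\E\cod K+\rho-\E\cod(K+V_{ij})\\
&\geq \tfrac{9}{10}\E\cod K+\rho-e.
\end{align*}
Use this first with $K=V_{14}$, $(i,j)=(1,3)$ and $l=3$, and then with
$K=V_{14} \cap V_{13}$, $(i,j)=(2,4)$ and $l=2$. For $W:=V_{14} \cap
V_{13} \cap V_{24}$ we get
\begin{equation*}
\E\cod W \geq \tfrac52\rho-2e.
\end{equation*}

Given $Q_1+Q_2$ and $Q_3+Q_4$, the three variables $Q_1+Q_3$, $Q_1+Q_4$
and $Q_2+Q_4$ are translates of each other. Since $\pi_W$ is determined
by $\pi_{13}$, $\pi_{14}$ and $\pi_{24}$, it follows that
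\begin{equation*}
H(\pi_W(Q_1+Q_3)|Q_1+Q_2,Q_3+Q_4,\tau) \leq 3e.
\end{equation*}
Consequently $F(Q^+)=\df Q^{+-} \geq \E\cod W-3e$, and \eqref{errors}
gives
\begin{equation}\label{gain}
F(X^{++}) \geq \tfrac52F(X^+)-165\Delta.
\end{equation}

\emph{Step 4: conclusion.} Let $\Sigma$ be the sum in the statement.
Applying \eqref{fibring} to $X^+$, $X^-$ and $X$ gives $\Sigma \geq
4F(X)+2\Delta$. Using \eqref{gain} in place of the first of these gives
\begin{equation*}
\Sigma \geq \tfrac52F(X^+)+2F(X^-)-165\Delta \geq \tfrac92F(X)-163\Delta.
\end{equation*}
Add $82$ times the first bound to the second to get $\Sigma \geq
(4+\frac{1}{166})F(X)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{growth}]
Write $M=2^J$. An observation through $X^-$ can be simulated from one
through $X$ by adding fresh noise, and an observation through $X^+$ is a
pair of observations through $X$. By induction, an observation through
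any descendant of $X$ of generation at most $J$ can be simulated from one
through $X^{(M)}$. By \eqref{obs} and the data processing inequality,
all these descendants are $\frac{1}{10}$-spread.

Let $0 \leq i<J$ and $k:=\lfloor (J-i)/2 \rfloor$. The source $X^{(2^i)}$
is the descendant $X^{+\dots+}$ of generation $i$. Sum $F$ over its
$4^k$ descendants $2k$ generations later. By Lemma \ref{twogen} the sum
is at least $4^k(1+\eta)^kF(X^{(2^i)})$, and by \eqref{conserve} it is at
most $4^k\df X^{(2^i)}$. Thus
\begin{equation*}
\df X^{(2^{i+1})}=2\df X^{(2^i)}-F(X^{(2^i)}) \geq
2\left(1-\tfrac12(1+\eta)^{-k}\right)\df X^{(2^i)}.
\end{equation*}
Each $k$ arises from at most two values of $i$, so we may take
\begin{equation*}
c_1:=\prod_{k=0}^\infty{\left(1-\tfrac12(1+\eta)^{-k}\right)^2}>0.
\qedhere
\end{equation*}
\end{proof}

\section{Proof of Theorem \ref{mixing}}\label{sampling}

Here is the idea. If $g$ is bounded then $\E g(x+Z)$ can be estimated
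from $m$ observations of $x$ with error about $m^{-1/2}$. If $Z^{(m)}$ is
spread, Proposition \ref{contract} says that these observations lose a
fixed proportion of any information about $x$. The two facts are
compatible only if $\E g(x+Z)$ is concentrated as a function of $x$. The
precise statement is as follows, and we prove it after the theorem.
\begin{lemma}\label{test}
Let $(Z;\sigma)$ be a source on $G$ such that $Z^{(m)}$ is
$\kappa_0$-spread, and let $B$ be an independent $G$-valued random
variable. Let $g(y,\sigma)$ take values in $[-2,2]$ and satisfy
$\E g(u,\sigma)=0$, where $u$ is uniform on $G$ and independent of
$\sigma$. Then
\begin{equation*}
\E g(B+Z,\sigma) \leq \frac12\E g(u,\sigma)^2+\frac{16\df B}{c_0m}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{mixing}]
If $\kappa>\kappa_0/2$ then the result follows from Pinsker's inequality,
since $\df(Z+B) \leq \df B$. Otherwise put $m:=\lfloor
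\kappa_0/(2\kappa) \rfloor \geq \kappa_0/(4\kappa)$.

The source $Z^{(m)}$ need not be spread, so we first cut $G$ into layers.
If $V$ is a proper subspace then Lemma \ref{localize}, applied to $Z/V$,
gives $V' \geq V$ with
\begin{equation*}
\cod V' \leq \kappa_0^{-1}m\df(Z/V) \leq \tfrac12\cod V
\end{equation*}
such that $((Z/V)_{V'/V})^{(m)}$ is $\kappa_0$-spread. Starting from
$\{0\}$ and repeating this, we reach $G$. Numbering the subspaces in
reverse, we have a chain $G=V_0>\dots>V_r=\{0\}$ for which every
$(L_iZ)^{(m)}$ is $\kappa_0$-spread.

Let $\omega_i$ and $\beta_i$ be the labels of $L_iZ$ and $L_iB$, and put
$Y:=Z+B$. Let $h_i$ be the density, with respect to $\mu_{G_i}$, of
$Y[i]$ given $(\omega_i,\beta_i)$. Define
\begin{equation*}
\epsilon_i:=\int{(h_i-2)_+d\mu_{G_i}}, \quad
g_i:=\min\{h_i,2\}-1+\epsilon_i, \quad
v_i:=\int{g_i^2d\mu_{G_i}}.
\end{equation*}
All three depend on $(\omega_i,\beta_i)$. The function $g_i$ has mean
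zero, takes values in $[-1,2]$, and equals $1+\epsilon_i$ wherever
$h_i>2$. Since $h_i=g_i+(h_i-2)_++1-\epsilon_i$, we have
\begin{equation*}
\int{g_ih_id\mu_{G_i}}=v_i+\epsilon_i(1+\epsilon_i) \geq v_i+\epsilon_i.
\end{equation*}
Fix $\beta_i$, apply Lemma \ref{test} to $L_iZ$, $g_i$ and the conditional
law of $B[i]$, and then average over $\beta_i$. This gives
$\E(v_i/2+\epsilon_i) \leq 16\df(L_iB)/(c_0m)$, and so
\begin{equation}\label{total}
\sum_{i=1}^r{\E(v_i/2+\epsilon_i)} \leq \delta:=\frac{16\df B}{c_0m}
\ll \kappa\df B.
\end{equation}

We now modify $Y$, using fresh randomness in each layer. Let
$\tilde{Y}[i]$ be $Y[i]$ with probability $\min\{1,2/h_i(Y[i])\}$, and a
uniform element of $G_i$ otherwise. Then
\begin{equation*}
\mathbb{P}(\tilde{Y} \neq Y) \leq \sum_i{\E\epsilon_i} \leq \delta.
\end{equation*}
The variables $\tilde{Y}[1],\dots,\tilde{Y}[i-1]$ depend only on
$(\omega_i,\beta_i)$ and the randomness used in the earlier layers. Given
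all of these, $\tilde{Y}[i]$ has density $1+g_i$, whose divergence from
$\mu_{G_i}$ is at most $v_i$. Let $\tilde{\nu}_\sigma$ be the law of
$\tilde{Y}$ given $\sigma$. The chain rule and convexity give
\begin{equation*}
\E\KL(\tilde{\nu}_\sigma\|\mu_G) \leq \sum_i{\E v_i} \leq 2\delta.
\end{equation*}
By Pinsker's inequality $\E\TV(\nu_\sigma,\mu_G) \leq
\delta+\sqrt{\delta}$. The left hand side is also at most $1$, and hence
at most $2\sqrt{\delta}$. The theorem follows from \eqref{total}.
\end{proof}

It remains to prove the lemma. The use of sampling goes back to Croot
and Sisask \cite{CS}. Like Fei \cite{F} we keep the whole distribution of
the samples, and like Hosseini, Kelley and Lovett \cite{HKL} we work
with an exponential tilt. The passage from entropy to concentration is a
version of Herbst's argument, for which see \cite{Le}. We repeatedly use
the standard variational inequality
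\begin{equation}\label{dv}
\int{\psi\,dP} \leq \KL(P\|P_0)+\ln\int{e^\psi dP_0},
\end{equation}
valid for probability measures $P,P_0$ and real functions $\psi$.

\begin{proof}[Proof of Lemma \ref{test}]
We may assume that every value of $\sigma$ has positive probability.
For a real function $w(y,\sigma)$ put
\begin{equation*}
\langle w \rangle:=\E w(u,\sigma), \quad
\phi_w(x):=\E w(x+Z,\sigma), \quad
\Lambda(w):=\ln\int{e^{m\phi_w}d\mu_G}.
\end{equation*}
Let $\theta:=c_0/8$, and let $K \geq 0$ be the least number such that
\begin{equation}\label{defK}
\Lambda(w) \leq m\langle w \rangle+Km\langle w^2 \rangle
\text{ whenever } \|w\|_\infty \leq \theta.
\end{equation}
This number is finite: Hoeffding's lemma gives $\Lambda(w)-m\langle w
\rangle \leq m^2\|w\|_\infty^2/2$, and $w$ ranges over a finite
dimensional space. We shall show that $K \leq 8/c_0$.

Fix $w$ with $\|w\|_\infty \leq \theta$ and put $v:=\langle w^2 \rangle$.
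Let $\nu$ be the probability measure with density
$e^{m\phi_w-\Lambda(w)}$, and put
\begin{equation*}
E:=\KL(\nu\|\mu_G)=m\int{\phi_wd\nu}-\Lambda(w).
\end{equation*}
Let $P$ be the law of $(X+Z_j,\sigma_j)_{j=1}^m$, where $X \sim \nu$ and
the $(Z_j;\sigma_j)$ are independent copies of $Z$, independent of $X$.
Let $P_0$ be the corresponding law when $X$ is uniform. Then
$\KL(P\|P_0)=(\ln 2)\df(X+Z^{(m)})$, so Proposition \ref{contract} gives
\begin{equation*}
\KL(P\|P_0) \leq (1-c_0)E.
\end{equation*}

Apply \eqref{dv} with $\psi:=\sum_j\ln(1+w(y_j,\sigma_j))$. We have
\begin{equation*}
\int{e^\psi dP_0}=\int{(1+\phi_w)^md\mu_G} \leq e^{\Lambda(w)}
\text{ and }
\int{\psi\,dP} \geq m\int{(\phi_w-\phi_{w^2})d\nu},
\end{equation*}
the latter because $\ln(1+t) \geq t-t^2$ for $|t| \leq 1/2$. Hence
$\KL(P\|P_0) \geq E-m\int\phi_{w^2}d\nu$, and so
\begin{equation*}
c_0E \leq m\int{\phi_{w^2}d\nu}.
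\end{equation*}
The function $w^2/\theta$ is bounded by $\theta$, has mean $v/\theta$, and
has mean square at most $v$. By \eqref{dv} and \eqref{defK},
\begin{equation*}
m\int{\phi_{w^2}d\nu} \leq \theta\left(E+\Lambda(w^2/\theta)\right)
\leq \theta E+(1+\theta K)mv.
\end{equation*}
As $c_0-\theta \geq c_0/2$, the last two displays give $E \leq
(2/c_0+K/4)mv$.

Finally, \eqref{dv} applied to $m\phi_w/2$ gives $\frac12(E+\Lambda(w))
\leq E+\Lambda(w/2)$. Therefore
\begin{equation*}
\Lambda(w) \leq 2\Lambda(w/2)+E \leq
m\langle w \rangle+\left(\tfrac34K+2/c_0\right)mv.
\end{equation*}
By minimality $K \leq \frac34K+2/c_0$, that is $K \leq 8/c_0$.

Now take $w=tg$ with $t:=c_0/16$. By \eqref{dv} for the law of $B$, and
\eqref{defK},
\begin{equation*}
mt\,\E g(B+Z,\sigma) \leq (\ln 2)\df B+Kmt^2\langle g^2 \rangle.
\end{equation*}
Divide by $mt$ and note that $Kt \leq 1/2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{tree}

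Consider first the model case, treated in \cite{ZS}, in which the
certificates are subspaces. If $f(x)=1$ and $f(y)=0$ then the cosets
$x+A_x$ and $y+A_y$ are disjoint, so some non-zero linear form vanishes
on both $A_x$ and $A_y$. Querying the forms which define $A_y$ thus lowers
the codimension of every surviving $1$-certificate, and this can happen
only as often as the largest of those codimensions allows.

For sumset certificates we replace codimension by deficiency. Theorem
\ref{mixing} will show that, for any distribution on the surviving
$1$-inputs, some batch of queries lowers the average deficiency by
$\Omega(1/s^0(f))$ per query. The difficulty is that the batch depends on
the distribution, whereas a tree must make progress on all inputs at
once. We overcome this by allowing the potential to take credit for a
random batch of future queries, and then uncrossing as in submodular
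optimization \cite{Lo}.

Put $G:=\F_2^n$, $a:=s^1(f)$ and $b:=s^0(f)$, and fix certificates $A_x$
for all $x \in G$. Let $\kappa:=c/b$, where the absolute constant $c>0$ is
so small that the bound in Theorem \ref{mixing} is less than $1/2$
whenever $\df B \leq b$.

For $x \in f^{-1}(1)$ let $Z_x$ be uniform on $A_x$, and for $W \leq G$
put
\begin{equation*}
\Phi_x(W):=\df (Z_x)_W=\dim W+H(\pi_WZ_x)-H(Z_x).
\end{equation*}
By \eqref{split} we have $0 \leq \Phi_x(W) \leq a$. The map $\pi_{W \cap
W'}$ carries the same information as $(\pi_W,\pi_{W'})$, while
$\pi_{W+W'}$ is a function of either one. So submodularity of entropy
gives
\begin{equation}\label{submod}
\Phi_x(W \cap W')+\Phi_x(W+W') \leq \Phi_x(W)+\Phi_x(W').
\end{equation}
If $P$ is a coset of a subspace $V$ and meets $f^{-1}(1)$, define
\begin{equation*}
\Psi(P):=\min_\lambda\ \max_{x \in P \cap f^{-1}(1)}\
\E_{W \sim \lambda}\big(\Phi_x(W)+\kappa(\dim V-\dim W)\big),
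\end{equation*}
where $\lambda$ ranges over probability distributions on the subspaces of
$V$. If $P$ does not meet $f^{-1}(1)$, put $\Psi(P):=0$. Taking $\lambda$
to be the point mass at $V$ shows that $0 \leq \Psi(P) \leq a$.

\begin{lemma}\label{iteration}\emph{(Iteration lemma)}
Let $P$ be a coset of $V$ on which $f$ is not constant. Then there is a
proper subspace $V'$ of $V$ such that every coset $P' \subset P$ of $V'$
has
\begin{equation*}
\Psi(P') \leq \Psi(P)-\kappa(\dim V-\dim V').
\end{equation*}
\end{lemma}
\begin{proof}
Among the distributions attaining $\Psi(P)$, choose $\lambda$ to maximize
$\E(\dim W)^2$. Its support is a chain. Indeed, if it contained
incomparable $W$ and $W'$ then we could move a small equal mass from
these to $W \cap W'$ and $W+W'$. This preserves $\E\dim W$, increases no
$\E\Phi_x(W)$ by \eqref{submod}, and strictly increases $\E(\dim W)^2$.

Let $V'$ be the largest member of the chain. If $P'$ meets $f^{-1}(1)$
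then $\lambda$ is admissible in the definition of $\Psi(P')$, and the
required inequality follows. If it does not then the inequality holds
because $\Phi_x \geq 0$. It remains to show that $V' \neq V$.

Suppose that $V'=V$. The number $\Psi(P)$ is the value of a finite
zero-sum game in which $\lambda$ is an optimal strategy. By the minimax
theorem there is a distribution $q$ on $P \cap f^{-1}(1)$ to which every
subspace in the support of $\lambda$ is a best response. In particular
$V$ is one, so
\begin{equation*}
\E_{x \sim q}\big(\Phi_x(V)-\Phi_x(W)\big) \leq \kappa(\dim V-\dim W)
\text{ for all } W \leq V.
\end{equation*}
Let $Z$ be the source $(Z_x;x)$ with $x \sim q$. By \eqref{layer} and
\eqref{split} the left hand side is $\df(Z_V/W)$. Thus $Z_V$ is
$\kappa$-spread on $V$.

Choose $y \in P$ with $f(y)=0$. The set $A_y$ has relative density at
least $2^{-b}$ on some coset of $V$. Translating, we get $A^0 \subset V$ of
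relative density at least $2^{-b}$ with $y+A^0+A^0 \subset f^{-1}(0)$. Let
$B$ be uniform on $A^0$, so that $\df B \leq b$ as a source on $V$.

Given its label $(x,\pi_VZ_x)$, the source $Z_V$ is supported on a set
$A^1 \subset V$ which is a translate of a subset of $A_x$. Hence
$x+A^1+A^1 \subset f^{-1}(1)$, and this set is disjoint from $y+A^0+A^0$.
Equivalently, $A^1+A^0$ is disjoint from its translate by $x+y \in V$, so
\begin{equation*}
|A^1+A^0| \leq |V|/2.
\end{equation*}
Every conditional law of $Z_V+B$ is therefore at total variation
distance at least $1/2$ from $\mu_V$. By the choice of $\kappa$ this
contradicts Theorem \ref{mixing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on $\dim P$ that $f$ can be computed on any affine
subspace $P$ with at most $\Psi(P)/\kappa$ parity queries. If $f$ is
constant on $P$ then none are needed. Otherwise take $V'$ from Lemma
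\ref{iteration}. With $\dim V-\dim V'$ queries we identify the coset $P'$
of $V'$ containing the input, and by induction the total number of
queries is at most
\begin{equation*}
\dim V-\dim V'+\Psi(P')/\kappa \leq \Psi(P)/\kappa.
\end{equation*}
Taking $P=G$ gives $\pdt(f) \leq a/\kappa=c^{-1}s^0(f)s^1(f)$.
\end{proof}

\end{document}
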